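\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage,enumerate,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\e}{\epsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title{Sticky particles and the kinetic coagulation equation\\ in two or more spatial dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
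\maketitle

\begin{abstract}
We study finitely many spheres which move on straight lines in $\R^d$, $d\ge 2$, and merge on contact while conserving mass, momentum and volume. The dynamics is deterministic, and only the initial configuration is random. We prove that in the Boltzmann--Grad limit this system is described for all times by the kinetic coagulation equation: every limit of the empirical measure is almost surely a global weak solution. Neither smallness of the data nor regularity of the limit is assumed. The empirical measure converges in probability for as long as a regular solution exists.
\end{abstract}

\section{Introduction}

This paper concerns the many-particle limit of sticky particles in $\R^d$ with $d\ge 2$. On the line, finite systems of sticky point masses lead to global solutions of the pressureless Euler equations, and Hynd \cite{Hynd} showed that this remains true in the presence of a semiconvex interaction. In higher dimensions typical points never meet, so the particles must be given a size. Our objective is to identify the limit, for all times, when this size gives a mean free path of order one.

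The limit is governed by the {\it kinetic coagulation equation}
\be\label{KCE}
\partial_tf_m+v\cdot\nabla_xf_m=Q_m^+(f)-Q_m^-(f),\qquad m\in\N.
\ee
The unknown $f_m(t,x,v)$ is the number density of spheres of mass $m$ with position $x$ and velocity $v$. The gain and loss terms are
\begin{align*}
Q^+_m(f)(v)&=\frac12\sum_{j+k=m}\int_{\R^d}a_{jk}(w)\,f_j\Big(v+\frac km w\Big)f_k\Big(v-\frac jm w\Big)dw,\\
Q^-_m(f)(v)&=f_m(v)\sum_{k\ge1}\int_{\R^d}a_{mk}(v-v')f_k(v')\,dv',
\end{align*}
where
$$
a_{jk}(w)=\kappa\,(j^{1/d}+k^{1/d})^{d-1}|w|
$$
and $\kappa$ is the volume of the unit ball of $\R^{d-1}$. Formally, the pressureless Euler equations describe the special states of \eqref{KCE} in which all spheres at a given point have the same velocity.

We write $\Z=\R^d\times\R^d$. Initially all spheres have mass one. Our standing assumption on their density $f_0$ is
\be\label{data}
0\le f_0(x,v)\le \rho(x)e^{-\beta|v|^2}\quad\text{for some $\beta>0$ and $\rho\in L^1(\R^d)\cap L^\infty(\R^d)$.}
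\ee

\begin{defn}\label{WeakDef}
A sequence $f=(f_m)_{m\in\N}$ of nonnegative functions $f_m\in C([0,\infty);L^1(\Z))$ is a {\it weak solution} of \eqref{KCE} with initial datum $f_0$ if $Q_m^\pm(f)\in L^1((0,T)\times\Z)$ for all $m$ and $T$, and if for all $m$ and $t\ge0$
\be\label{mild}
f_m(t,x+tv,v)=1_{\{m=1\}}f_0(x,v)+\int_0^t\big(Q^+_m(f)-Q_m^-(f)\big)(s,x+sv,v)\,ds
\ee
in $L^1(\Z)$ and
\be\label{energy}
\sum_{m\ge1}\int_\Z m(1+|v|^2)f_m(t)\,dxdv\le\int_\Z(1+|v|^2)f_0\,dxdv.
\ee
Set $\psi(m,v)=m^{(d-1)/d}(1+|v|)$. The solution is {\it regular on $[0,T]$} if
\be\label{regular}
\int_0^T\Big\|\sum_{m\ge1}\int_{\R^d}\psi(m,v)^2f_m(t,\cdot,v)\,dv\Big\|_{L^\infty(\R^d)}dt<\infty.
\ee
\end{defn}

\begin{rem}
Formula \eqref{mild} implies \eqref{KCE} in the sense of distributions. No renormalization is needed.
\end{rem}

The particle system depends on a parameter $\e\in(0,1]$. A particle of mass $m$ is a closed ball of radius $\e m^{1/d}$, and it moves with constant velocity until it meets another one. The two are then replaced by a single ball with their total mass, center of mass and momentum. Overlapping balls, whether present initially or created by a merger, are merged at once in the same way. The initial positions and velocities form a Poisson point process $\omega$ on $\Z$ with intensity $\mu f_0$, where
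\be\label{BG}
\mu=\e^{1-d}.
\ee
This is the Boltzmann--Grad scaling. The {\it empirical measure} $f^\e_m(t)$ gives weight $1/\mu$ to the position and velocity of each sphere of mass $m$ present at time $t$.

Let $\cM$ be the space of Radon measures on $\Z$ with the vague topology. We regard $f^\e=(f^\e_m)_{m\in\N}$ as a random element of the Skorokhod space $D([0,\infty);\cM^\N)$. Our main result is the following.

\begin{thm}\label{mainThm}
Suppose $d\ge2$ and $f_0$ satisfies \eqref{data}. Every sequence $\e\to0$ has a subsequence along which $f^\e$ converges in law. Every such limit is almost surely a weak solution of \eqref{KCE} on $[0,\infty)$ with initial datum $f_0$.
\end{thm}

The limit is deterministic wherever the equation has a regular solution.

\begin{thm}\label{convThm}
Suppose $d\ge 2$ and $f_0$ satisfies \eqref{data}.
\begin{enumerate}[(i)]
\item If a weak solution $f$ is regular on $[0,T]$, then all weak solutions with datum $f_0$ agree with it on $[0,T]$. Moreover, for each $m\in\N$ and $\phi\in C_c(\Z)$,
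$$
\sup_{t\le T}\Big|\int_\Z\phi\,df_m^\e(t)-\int_\Z\phi f_m(t)\,dxdv\Big|\rightarrow0\quad\text{in probability as $\e\to0$.}
$$
\item The hypothesis of $(i)$ holds for some $T>0$. It holds for every $T$ if $f_0\le\alpha e^{-|x|^2-|v|^2}$ with $\alpha$ below a constant depending on $d$.
\item Suppose $f_0$ vanishes for $|v|>V_0$ and $f_0(x,v)=G(v)$ for $|x|<R_0$. Then in the cone $|x|+V_0t<R_0$, the empirical measure converges vaguely in probability to the spatially homogeneous solution of \eqref{KCE} with datum $G$.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{mainThm} does not sum a series in the number of collisions. It starts from the following observation. A sphere present at time $t$ has had no effect on the other particles, since everything it has touched is part of it. Its constituents can therefore be deleted without changing the motion of the rest. For Poisson data, this shows that the spheres {\it present} at time $t$ have asymptotically the same statistics as the spheres which {\it could be inserted} without touching the system before time $t$. For each fixed mass, the latter have a bounded density in phase space, whatever the rest of the system does. Velocity averaging then gives molecular chaos. Spheres of large mass are handled separately, using that their cross section per unit mass is small.

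Sticky particles on the line were treated by E, Rykov and Sinai \cite{ERS} and by Brenier and Grenier \cite{BG}; see \cite{HK} for a recent account. For $d\ge2$, Bressan and Nguyen \cite{BN} showed that sticky solutions of the pressureless Euler equations can fail to exist or to be unique. Bianchini and Daneri \cite{BD} showed that for generic measure data the particles never collide. The system of sticky spheres goes back to Carnevale, Pomeau and Young \cite{CPY}. Escobedo, Lauren\c{c}ot and Mischler \cite{ELM} constructed weak solutions of the version of \eqref{KCE} with a continuous mass variable.

We know of no earlier derivation of \eqref{KCE} from deterministic dynamics, even for short times. Coagulation equations have been derived for Brownian particles \cite{LN,HR}. The closest deterministic results are those of Matthies and Theil \cite{MT1,MT2} on spheres which annihilate on contact, so that no new trajectories are created, and of Nota and Vel\'azquez \cite{NV} on a single sphere absorbing fixed obstacles. For elastic spheres, the Boltzmann equation was derived by Lanford \cite{Lanford} for short times, by Illner and Pulvirenti \cite{IP} near vacuum, and by Deng, Hani and Ma \cite{DHM} for as long as a regular solution exists. Theorem \ref{convThm} is the counterpart of these results. The counterpart of Theorem \ref{mainThm} would be a derivation of the global solutions of DiPerna and Lions \cite{DL}. To our knowledge, this has been achieved only for models with random collisions \cite{Rez}.

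Several of our tools come from earlier work. The decomposition of a Poisson gas into dynamical clusters appears in \cite{BGSS}, where it is used for short times. Velocity averaging is taken from \cite{GLPS}, and it was applied to a particle system in \cite{Rez}. The uniqueness argument adapts that of Norris \cite{Norris}, and the bound near vacuum follows Illner and Shinbrot \cite{IS}.

Some questions are left open. We do not prove that weak solutions are unique or conserve mass beyond the time of regularity. Unlike \cite{Hynd}, we include no interaction potential, and \eqref{data} excludes data with a single velocity at each point. We also do not treat the dense regime $\mu\e^{d-1}\to\infty$.

Section \ref{TrajSect} contains two deterministic facts about the trajectories. In section \ref{ClusterSect}, we introduce measures on the space of clusters and prove molecular chaos. The two theorems are proved in section \ref{SolnSect}, and the velocity averaging estimate is proved in the appendix.

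\section{Sticky particle trajectories}\label{TrajSect}

In this section, we define the dynamics precisely and show that it is local. We then estimate the volume swept by the spheres. Nothing here is random.

\subsection{Averaging property and locality}

For $z=(x,v)\in\Z$, we write $z(t)=x+tv$. For a finite nonempty set $A\subset\Z$, put
$$
z_A=(x_A,v_A)=\frac1{|A|}\sum_{z\in A}z,\qquad B_A(t)=\big\{y\in\R^d:|y-z_A(t)|\le\e|A|^{1/d}\big\}.
$$
Mergers conserve momentum and center of mass. Consequently, a sphere made of the particles with initial data in $A$ occupies $B_A(t)$, regardless of how it was formed. This is a form of the averaging property used in \cite{Hynd}. It allows us to describe the evolution of a finite set $\omega\subset\Z$ by partitions.

Order disjoint sets by their lexicographically least elements, and order pairs of sets lexicographically. Start at time $0$ with the partition of $\omega$ into singletons. Given the current partition and the current time $s$, let $t\ge s$ be the first time at which the balls of two members intersect. Replace the first such pair by its union, and continue from time $t$. We call this step a {\it merger}. There are at most $|\omega|-1$ of them, so the evolution is defined for all times.

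A set which belongs to the partition at some stage is a {\it cluster} of $\omega$. Its {\it lifetime} is the closed interval from the time it appears to the time it is absorbed, and it may be a single point. We write $\cP_t(\omega)$ for the partition after all mergers at times $\le t$.

Two further times will be needed. Let $\sigma(A)$ be the time at which $A$, evolving alone, becomes a single cluster. For disjoint $\omega_1,\dots,\omega_p$, call a merger in the evolution of their union {\it mixed} if it joins points of different $\omega_i$. Let $\theta(\omega_1,\omega_2)$ be the time of the first mixed merger in the evolution of $\omega_1\cup\omega_2$. Either time is $\infty$ if the event never occurs. Note that $\sigma$ is invariant under spatial translations and vanishes on singletons.

\begin{lem}\label{Locality}
Let $\omega_1,\dots,\omega_p$ be disjoint finite sets, and consider the evolution of their union.
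\begin{enumerate}[(i)]
\item Until the first mixed merger, each $\omega_i$ evolves as it would alone.
\item The first mixed merger occurs at time $\min_{i<j}\theta(\omega_i,\omega_j)$.
\item Disjoint sets $A_1,\dots,A_p\subset\omega$ all belong to $\cP_t(\omega)$ if and only if
$$
\sigma(A_i)\le t,\qquad\theta(A_i,A_j)>t,\qquad\theta\Big(A_i,\omega\setminus\bigcup_lA_l\Big)>t
$$
for all $i$ and all $j\ne i$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\omega'$ be the union of some of the $\omega_i$. Suppose no mixed merger has occurred and the current partition, restricted to $\omega'$, is a stage of the evolution of $\omega'$. An evolution moves past a given time only when its balls are disjoint at that time. Also, the order of two pairs does not depend on the other particles. So if the next merger takes place within $\omega'$, it is the next merger in the evolution of $\omega'$. Likewise, if the union moves past a time without a further merger within $\omega'$, then so does $\omega'$.

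By induction, the two evolutions agree on $\omega'$ until the first mixed merger. They also agree on this merger if it takes place within $\omega'$. Taking $\omega'=\omega_i$ gives $(i)$, and taking $\omega'=\omega_i\cup\omega_j$ gives $(ii)$. Part $(iii)$ follows on applying $(i)$ and $(ii)$ to the sets $A_i$ and the complement of their union.
\end{proof}

\begin{rem}\label{ClusterRem}
By part $(i)$, a cluster $A$ of $\omega$ appears at time $\sigma(A)$, through the same mergers as when it evolves alone. If it is absorbed, this happens at time $\theta(A,\omega\setminus A)$, and its partner is a cluster of $\omega\setminus A$.
\end{rem}

\subsection{Volume estimate}

For a finite set $\omega$, define
$$
M=\frac1\mu\sum_{(x,v)\in\omega}(1+|v|),\qquad R=\e M\log(2+|\omega|).
$$
For $|A|=m$, we write $V\in(\R^d)^m$ for the list of velocities in $A$, and $A+y$ for the spatial translate of $A$ by $y$. The next lemma bounds the set of places from which a small group of particles would hit the system during a given time interval.

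\begin{lem}\label{Sweep}
Let $K\ge1$ and $L\ge0$ be integers, let $I\subset[0,\infty)$ be an interval of length $h$, and suppose $|A|\le K$. Consider the set of $y\in\R^d$ such that $\theta(A+y,\omega)\in I$ and the first mixed merger involves a cluster of $\omega$ of mass greater than $L$. Its Lebesgue measure is at most
$$
C(1+|V|)\left(\frac{hM}{(1+L)^{1/d}}+(1+L)R\right),
$$
where $C$ depends only on $d$ and $K$.
\end{lem}
\begin{proof}
1. We may assume $I=[s,s+h]$. Fix $w\in\R^d$. For a cluster $D$ of $\omega$ with lifetime $J_D$, let $\Omega_D(t)$ be the ball with center $z_D(t)-tw$ and radius $\e(|D|^{1/d}+K^{1/d})$. Put
$$
U_D=\bigcup_{t\in I\cap J_D}\Omega_D(t),\qquad U(w)=\bigcup_{|D|>L}U_D.
$$
By Lemma \ref{Locality}, each $y$ in question satisfies $x_S+y\in U(v_S)$ for some nonempty $S\subset A$. It therefore suffices to bound $|U(w)|$ as claimed, with $|w|$ in place of $|V|$.

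2. Each nonempty $U_D$ consists of its first ball and a remainder of volume at most $C\e^{d-1}|D|^{(d-1)/d}|v_D-w|\,|I\cap J_D|$. By the averaging property, $\sum_{D\in\cP_t(\omega)}|D|(1+|v_D|)\le\mu M$. In view of \eqref{BG}, the remainders have total volume at most
$$
\frac C\mu\int_I\sum_{D\in\cP_t(\omega),\,|D|>L}|D|^{(d-1)/d}(|v_D|+|w|)\,dt\le\frac{C(1+|w|)hM}{(1+L)^{1/d}}.
$$

3. The first ball of $U_D$ has volume at most $C\e^d|D|$. The clusters which appeared before time $s$ and whose lifetime contains $s$ are disjoint. These clusters and the singletons thus contribute at most $C\e^d|\omega|$.

Any other $D$ is formed at a time $t\in I$ from clusters $D'$ and $D''$ with $|D'|\ge|D''|$. If $|D'|\le L$, then $|D|\le 2L$, and all such $D$ contribute at most $C\e^dL|\omega|$. If $|D'|>L$, then $\Omega_{D'}(t)\subset U_{D'}$ has already been counted at an earlier stage. The centers of $\Omega_D(t)$ and $\Omega_{D'}(t)$, and also their radii, differ by at most $2\e|D'|^{1/d}|D''|/|D'|$. Hence
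$$
|\Omega_D(t)\setminus\Omega_{D'}(t)|\le C\e^d|D''|.
$$
Each time a point of $\omega$ belongs to the lighter partner $D''$, the mass of its cluster at least doubles. The sum of $|D''|$ over all mergers is therefore at most $|\omega|\log_2|\omega|$. Since $\e^d|\omega|\le\e M$, the first balls contribute at most $C(1+L)R$ in all.
\end{proof}

\section{Measures on the space of clusters}\label{ClusterSect}

From now on, $\omega$ is the Poisson process with intensity $\mu f_0$. Since $\mu\ge1$ and $f_0$ has all velocity moments, every moment of $M$ is bounded uniformly in $\e$. As $|\omega|\le\mu M$, we also have
\be\label{Rsmall}
\lim_{\e\to0}\E R^2=0.
\ee
In this section, we fix $K\in\N$ and $T>0$. Constants $C$ may depend on $d,\rho,\beta,K,T$ and on fixed test functions. They do not depend on $\e$ or $\omega$, or on the parameters $h,\delta,L,r$ below.

\subsection{Possible clusters}

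We identify sets of $m$ points with elements of $\Z^m$ and define
$$
\lambda_m=\frac{\mu^{m-1}}{m!}f_0^{\otimes m}\,dz_1\cdots dz_m,\qquad\lambda=\sum_{m\ge1}\lambda_m.
$$
The multivariate Mecke formula \cite[Theorem 4.4]{LP} states that
\be\label{Mecke}
\frac1{\mu^p}\,\E\sum_{A_1,\dots,A_p}F\Big(A_1,\dots,A_p,\omega\setminus\bigcup_iA_i\Big)=\int\E F(A_1,\dots,A_p,\omega)\,d\lambda^{\otimes p}
\ee
for measurable $F\ge0$. The sum is over $p$-tuples of disjoint nonempty subsets of $\omega$.

Let
$$
\cC=\{A:|A|\le K,\ \sigma(A)\le T\}.
$$
A set $A$ is determined by its center $x_A$ and its {\it shape} $\hat A=A-x_A$. The shape determines $V$ and $\sigma(A)$. We normalize Lebesgue measure on shapes so that $dz_1\cdots dz_m=dx_A\,d\hat A$. Define
$$
\hat\lambda=\sum_{m\le K}\frac{\mu^{m-1}}{m!}\|\rho\|^m_\infty\,e^{-\beta|V|^2}1_{\{\sigma\le T\}}\,d\hat A,
$$
so that
\be\label{majorant}
\lambda|_\cC\le dx_A\otimes\hat\lambda.
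\ee

\begin{lem}\label{TreeLem}
For each $m\le K$, the images of $\lambda|_\cC$ and $\hat\lambda$ under $A\mapsto V\in(\R^d)^m$ have densities at most $Ce^{-\beta|V|^2/2}$. If these measures are restricted to $\{|A|\ge2,\ \sigma(A)\in I\}$, where $I\subset[0,T]$ is an interval of length $h\ge0$, this bound gains a factor $h+\e$. The image of $\lambda|_\cC$ under $A\mapsto z_A$ has density at most $C$.
\end{lem}
\begin{proof}
The mergers which form $A$ define a binary tree on its $m$ points, and the number of possible trees depends only on $m$. Fix one of them. To each merger of $A'$ and $A''$, associate the vector $y=x_{A'}-x_{A''}$. These $m-1$ vectors, together with either $x_A$ or $x_1$, are linear coordinates on $(\R^d)^m$ with Jacobian one.

If the merger occurs in a time interval of length $h$, then $|y+t(v_{A'}-v_{A''})|\le2\e K^{1/d}$ for some $t$ in this interval. For fixed $V$, this confines $y$ to a tube of volume at most
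\be\label{tube}
C\e^{d-1}(h+\e)(1+|V|).
\ee
The $m-1$ factors $\e^{d-1}$ cancel $\mu^{m-1}$. This proves the first bound for $\hat\lambda$. For $\lambda$, we bound all but one factor $\rho(x_i)$ by $\|\rho\|_\infty$ and integrate $\rho(x_1)$ over $x_1$. The factor $h+\e$ comes from the last merger. The final assertion follows from \eqref{majorant} and the bound for $\hat\lambda$.
\end{proof}

\subsection{Present and insertable clusters}

We will compare the two random measures
$$
\Lambda_t=\frac1\mu\sum_{A\in\cP_t(\omega)}\delta_A\qquad\text{and}\qquad\lambda_t^\omega=\lambda\big|_{\{A\,:\,\sigma(A)\le t<\theta(A,\omega)\}}.
$$
The first records the clusters present at time $t$. The second records the sets which could be added to $\omega$ and would then be clusters at time $t$.

\begin{prop}\label{Cavity}
Let $t\le T$ and $p\in\N$. Suppose $\Phi(A_1,\dots,A_p)$ is measurable, satisfies $|\Phi|\le1$, and vanishes unless all $|A_i|\le K$. Then
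$$
\left|\E\int\Phi\,d\Lambda_t^{\otimes p}-\E\int\Phi\,d(\lambda^\omega_t)^{\otimes p}\right|\le\frac{C_p}\mu.
$$
\end{prop}
\begin{proof}
At most $p^2|\omega|^{p-1}$ tuples of members of $\cP_t(\omega)$ contain a repetition. They contribute at most $C_p/\mu$ to the first expectation. The other tuples are disjoint. By \eqref{Mecke} and Lemma \ref{Locality} $(iii)$, their contribution is exactly
$$
\E\int\Phi\prod_{i<j}1_{\{\theta(A_i,A_j)>t\}}\,d(\lambda_t^\omega)^{\otimes p}.
$$
If $\theta(A,A')\le T$, then $B_S$ and $B_{S'}$ meet during $[0,T]$ for some $S\subset A$ and $S'\subset A'$. Given $A$ and the shape of $A'$, this confines $x_{A'}$ to at most $4^K$ tubes, each of volume at most $C\e^{d-1}(1+|V|+|V'|)$. By \eqref{majorant} and Lemma \ref{TreeLem}, such pairs in $\cC\times\cC$ have $\lambda\otimes\lambda$ measure at most $C/\mu$. Since $\lambda(\cC)\le C$, removing the product of indicators costs at most $C_p/\mu$.
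\end{proof}

It is essential that all $p$ clusters be observed at the same time. We never need to control the effect that an inserted cluster has after it touches the system.

We also record some counting estimates. Here the {\it number} of objects of a given kind means their count divided by $\mu$. Let $N_K(I)$ be the number of mergers at times in $I$ which produce a cluster of mass at most $K$.

\begin{cor}\label{Counts}
Let $I\subset[0,T]$ be an interval of length $h\ge0$. Below, $o(1)$ tends to $0$ as $\e\to0$ with the other parameters fixed.
\begin{enumerate}[(i)]
\item $\E N_K(I)\le C(h+\e)$ and $\E N_K(I)^2\le C(h+\e)^2+C/\mu$.
\item The expected number of clusters of mass at most $K$ which merge by time $T$ with a cluster of mass greater than $L\ge1$ is at most $CL^{-1/d}+o(1)$.
\item The expected number of clusters of mass at most $K$ which appear by time $T$ and have a lifetime of length at most $h$ is at most $Ch+o(1)$.
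\item The expected number of mergers counted by $N_K([0,T])$ in which a partner has speed at least $r$ is at most $C/r$.
\end{enumerate}
\end{cor}
\begin{proof}
We use \eqref{Mecke} and Remark \ref{ClusterRem} throughout. A merger counted by $N_K(I)$ produces a set $A$ with $2\le|A|\le K$ and $\sigma(A)\in I$. Lemma \ref{TreeLem} then gives the first bound in $(i)$ and controls the disjoint pairs in the second. Each point of $\omega$ lies in at most $K$ clusters of mass at most $K$, so at most $K^2|\omega|$ pairs intersect. This proves $(i)$. In $(iv)$, the new cluster has $|V|\ge r$, and Lemma \ref{TreeLem} applies again.

For $(ii)$ and $(iii)$, we use \eqref{majorant} and apply Lemma \ref{Sweep} to each fixed shape. In $(ii)$ we take the interval $[0,T]$. In $(iii)$ we take $L=0$ and the interval $[\sigma(A),\sigma(A)+h]$, which depends only on the shape. We then integrate against $\hat\lambda$, take expectations, and use \eqref{Rsmall}.
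\end{proof}

\subsection{Molecular chaos}

It is convenient to record a sphere by its line $z_A$, which is constant during its lifetime. We set
$$
\pi^\e_m(t)=\frac1\mu\sum_{A\in\cP_t(\omega),\,|A|=m}\delta_{z_A},\qquad\Gamma^\e_{jk}=\frac1\mu\sum\delta_{(t,z_A,z_{A'})}.
$$
The second sum is over the ordered pairs $(A,A')$ with $|A|=j$ and $|A'|=k$ which merge, and $t$ is the time of the merger. Thus $f^\e_m(t)$ is the image of $\pi_m^\e(t)$ under $(x,v)\mapsto(x+tv,v)$.

Fix $j,k\in\N$ and let $K=j+k$. Let $\tau(z,z')$ be the infimum of the times $t\in\R$ for which $|z(t)-z'(t)|\le\e(j^{1/d}+k^{1/d})$. For $\delta>0$, let $H_\delta$ be the Gaussian on $\R^d$ with Fourier transform $e^{-\delta|\xi|^2}$. Given an interval $I\subset[0,T]$, define
\begin{align*}
\cA^I_\e(u,u')&=\mu\iint1_{\{\tau(z,z')\in I\}}\,u(z)u'(z')\,dzdz',\\
\cB^I_\delta(u,u')&=\int_I\iint a_{jk}(v-v')H_\delta(z(t)-z'(t))\,u(z)u'(z')\,dzdz'dt,\\
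\cB^I_0(u,u')&=\int_I\iiint a_{jk}(v-v')\,u(x-tv,v)\,u'(x-tv',v')\,dxdvdv'dt.
\end{align*}
The form $\cB^I_\delta$ also makes sense for finite measures of compact support. In Proposition \ref{Averaging} we show that, for $u,u'\in L^2(\Z)$ with velocities in a fixed ball,
\be\label{avg}
|\cA_\e^I(u,u')-\cB^I_0(u,u')|\le C\e^{1/2}\|u\|_2\|u'\|_2,\qquad|\cB_\delta^I(u,u')-\cB^I_0(u,u')|\le C\delta^{1/4}\|u\|_2\|u'\|_2.
\ee

\begin{prop}\label{Chaos}
Let $\phi,\phi'\in C_c(\Z)$. For $q\in\N$, put $h=T/q$, $t_l=lh$ and $I_l=(t_{l-1},t_l]$. Then for each $\delta>0$,
$$
\limsup_{\e\to0}\E\left|\int1_{\{t\le T\}}\phi(z)\phi'(z')\,d\Gamma^\e_{jk}-\sum_{l=1}^q\cB^{I_l}_\delta\big(\phi\pi^\e_j(t_l),\phi'\pi^\e_k(t_l)\big)\right|\le C\left(h+\frac{\delta^{1/4}}h\right).
$$
\end{prop}
\begin{proof}
1. Let $I=(s,t]$ be one of the intervals $I_l$. For a set $D$ with $|D|=K$ and $\sigma(D)\in I$, let $\Psi_I(D)$ be the sum of $\phi(z_A)\phi'(z_{A'})$ over the ordered pairs $(A,A')$ with $|A|=j$ and $|A'|=k$ whose merger completes $D$ when $D$ evolves alone. There are at most two such pairs. For all other sets, put $\Psi_I=0$.

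For a measure $\nu$ on finite sets, let $\nu_{[m]}$ be the image of $\nu|_{\{|A|=m\}}$ under $A\mapsto z_A$. Define
$$
\Delta(\nu)=\int\Psi_I\,d\nu-\cB^I_\delta(\phi\nu_{[j]},\phi'\nu_{[k]}).
$$
We claim that
\be\label{slab}
\limsup_{\e\to0}\E\,\Delta(\Lambda_t)^2\le C(h^2+\delta^{1/4})^2.
\ee
The square $\Delta(\nu)^2$ is a sum of integrals against $\nu^{\otimes2}$, $\nu^{\otimes3}$ and $\nu^{\otimes4}$. For fixed $\delta$, their integrands are bounded uniformly in $\e$. By Proposition \ref{Cavity}, it suffices to prove \eqref{slab} with $\lambda_t^\omega$ in place of $\Lambda_t$.

2. Fix $\omega$, and let $g_m$ be the density of $(\lambda_t^\omega)_{[m]}$. By Lemma \ref{TreeLem}, $g_m\le C$ for $m\le K$. Consider the measure
$$
P=\mu\,\lambda_j\otimes\lambda_k=\binom Kj\lambda_K
$$
on pairs $(A,A')$. We have
$$
\int\Psi_I\,d\lambda_t^\omega=\int_{E_1}\phi(z_A)\phi'(z_{A'})\,dP,\qquad\cA_\e^I(\phi g_j,\phi'g_k)=\int_{E_2}\phi(z_A)\phi'(z_{A'})\,dP.
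$$
Here $E_1$ is the set on which $A\cup A'$, evolving alone, is completed by the merger of $A$ and $A'$ at a time in $I$, and $\theta(A\cup A',\omega)>t$. The set $E_2$ is defined by
$$
\sigma(A)\le t<\theta(A,\omega),\qquad\sigma(A')\le t<\theta(A',\omega),\qquad\tau(z_A,z_{A'})\in I.
$$
Both are contained in the set $E_0$ on which $\sigma(A),\sigma(A')\le t$ and the balls $B_A$ and $B_{A'}$ meet at some time in $I$.

3. We discard four subsets of $E_0$.

$(a)$ {\it The balls $B_A(s)$ and $B_{A'}(s)$ intersect.} Given $A$ and the shape of $A'$, the center $x_{A'}$ lies in a ball of volume $C\e^d$. By \eqref{majorant} and Lemma \ref{TreeLem}, this subset has $P$ measure at most $C\e$.

$(b)$ {\it The balls $B_S$ and $B_{S'}$ meet during $[0,T]$ for some nonempty $S\subset A$ and $S'\subset A'$ with $(S,S')\ne(A,A')$.} Given $A$ and the shape of $A'$, the center $x_{A'}$ lies in two tubes of radius $C\e$. Their directions are $v_A-v_{A'}$ and $v_S-v_{S'}$. If $\gamma$ is the angle between these vectors, the intersection has volume at most
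$$
C\e^{d-1}\min\{1+|V|+|V'|,\ \e/\sin\gamma\}.
$$
The linear map $(V,V')\mapsto(v_A-v_{A'},v_S-v_{S'})$ is onto $\R^{2d}$, and $d\ge2$. So $\sin\gamma>0$ for almost every $(V,V')$. By Lemma \ref{TreeLem} and dominated convergence, this subset has $P$ measure $o(1)$, uniformly in $\omega$.

$(c)$ {\it One of $\sigma(A)$, $\theta(A,\omega)$, $\sigma(A')$, $\theta(A',\omega)$ lies in $I$.} By symmetry, suppose it is one of the first two. For fixed $A$, the tube bound \eqref{tube} shows that the sets $A'$ with $(A,A')\in E_0$ have $\mu\lambda_k$ measure at most $C(h+\e)(1+|V|)$. By Lemmas \ref{TreeLem} and \ref{Sweep}, the integral of $1+|V|$ over the sets $A$ in question is at most $C(h+\e+hM+R)$. This subset thus has $P$ measure at most $C(h+\e)(h+\e+hM+R)$.

$(d)$ {\it Both $\sigma(A\cup A')$ and $\theta(A\cup A',\omega)$ lie in $I$.} We apply Lemma \ref{Sweep} to each shape of $A\cup A'$ and integrate over the shapes with $\sigma\in I$. By Lemma \ref{TreeLem}, this subset has $P$ measure at most $C(h+\e)(hM+R)$.

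4. On the rest of $E_0$, the sets $E_1$ and $E_2$ coincide. Indeed, the times at which $B_A$ and $B_{A'}$ meet form an interval. Since $(a)$ fails, $\tau=\tau(z_A,z_{A'})\in I$. Since $(c)$ fails, $\sigma(A),\sigma(A')\le s$. Since $(b)$ fails, there is no mixed merger of $A$ and $A'$ before time $\tau$. Therefore $A\cup A'$ is completed at time $\tau$ by the merger of $A$ and $A'$.

In particular, $\theta(A,A')>s$. By Lemma \ref{Locality}, $\theta(A\cup A',\omega)>s$ if and only if $\theta(A,\omega)>s$ and $\theta(A',\omega)>s$. None of these three times lies in $I$, because $(c)$ and $(d)$ fail. So we may replace $s$ by $t$ in this equivalence, which proves the assertion.

Combining steps 2--4 with \eqref{avg} gives
$$
|\Delta(\lambda_t^\omega)|\le C(h+\e)(h+\e+hM+R)+C\delta^{1/4}+o(1).
$$
The moment bounds for $M$ and \eqref{Rsmall} now imply \eqref{slab}.

5. The sum $\sum_l\int\Psi_{I_l}\,d\Lambda_{t_l}$ differs from $\int1_{\{t\le T\}}\phi\phi'\,d\Gamma^\e_{jk}$ in two ways. It omits the mergers at time $0$. It also omits the clusters which appear in some $I_l$ and are absorbed by time $t_l$. By Corollary \ref{Counts} $(i)$ and $(iii)$, the expected total of these omissions is at most $Ch+o(1)$. We conclude by summing the square roots of \eqref{slab} over the $T/h$ intervals.
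\end{proof}

\section{Solutions to the coagulation equation}\label{SolnSect}

We are now in a position to prove the two theorems stated in the introduction.

\subsection{Global limit}

\begin{proof}[Proof of Theorem \ref{mainThm}]
1. {\it Compactness.} Fix $m$ and $T$. Let $\varpi^\e(h)$ be the supremum of the total variation norm $\|\pi^\e_m(t)-\pi^\e_m(s)\|$ over $0\le s\le t\le T$ with $t-s\le h$. Take $h=T/q$ and the intervals $I_l$ as above. For each $L\ge1$,
$$
\varpi^\e(h)\le4\max_lN_{m+L}(I_l)+\sum_{k>L}\Gamma^\e_{mk}([0,T]\times\Z^2).
$$
We bound the maximum by $(\sum_lN_{m+L}(I_l)^2)^{1/2}$. Corollary \ref{Counts} $(i)$ and $(ii)$ then give
\be\label{modulus}
\limsup_{\e\to0}\E\,\varpi^\e(h)\le C_{m,L,T}\sqrt h+C_{m,T}L^{-1/d}.
\ee
The left side therefore tends to $0$ with $h$. Moreover, $\pi_m^\e(t)$ has mass at most $|\omega|/\mu$, and $\sum_{j,k}\Gamma^\e_{jk}$ has mass at most $2|\omega|/\mu$.

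It follows from the usual criteria \cite[Chapter 3]{EK} that $\pi^\e$ is tight in $D([0,\infty);\cM^\N)$ along any sequence $\e\to0$, and that its limits are continuous. The measures $\Gamma^\e_{jk}$ are tight in the vague topology on $[0,\infty)\times\Z^2$. By the law of large numbers, $\mu^{-1}\sum_{z\in\omega}\delta_z$ converges vaguely in probability to $f_0$, and its mass and energy converge as well.

We pass to a subsequence and use the Skorokhod representation theorem. We may then assume that all of these objects converge almost surely. In particular, $\pi^\e_m(t)\to\pi_m(t)$ vaguely, locally uniformly in $t$, and $\Gamma^\e_{jk}\to\Gamma_{jk}$ vaguely. Then $f^\e_m(t)$ converges in the same sense to the image $f_m(t)$ of $\pi_m(t)$ under $(x,v)\mapsto(x+tv,v)$. It remains to show that $f$ is almost surely a weak solution.

2. {\it Bounds on the limit.} Let $\phi\in C_c(\Z)$ with $0\le\phi\le1$, and let $t\le T$. By Proposition \ref{Cavity}, Lemma \ref{TreeLem} and Fatou's lemma,
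$$
\E\left(\int\phi\,d\pi_m(t)\right)^p\le\left(C_{m,T}\int\phi\,dz\right)^p
$$
for every $p$, with $C_{m,T}$ independent of $p$. We send $p\to\infty$ and use countably many $\phi$ and $t$. This shows that almost surely $\pi_m(t)$ has a density bounded by $C_{m,T}$ for all $t\le T$.

The total variation norm is lower semicontinuous under vague convergence. By \eqref{modulus} and Fatou's lemma, $\pi_m\in C([0,\infty);L^1(\Z))$ almost surely, and hence the same is true of $f_m$. Jensen's inequality gives
$$
\sum_{A\in\cP_t(\omega)}|A|(1+|v_A|^2)\le\sum_{(x,v)\in\omega}(1+|v|^2),
$$
and \eqref{energy} follows in the limit. Finally, $\sum_{j,k}\Gamma_{jk}$ has finite mass. By Corollary \ref{Counts} $(i)$, for each fixed $t$ it almost surely vanishes on $\{t\}\times\Z^2$.

3. {\it The collision measure.} The functional $\cB^I_\delta(\phi\,\cdot\,,\phi'\,\cdot\,)$ is continuous under vague convergence. Proposition \ref{Chaos} and Fatou's lemma therefore give
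$$
\E\left|\int1_{\{t\le T\}}\phi\phi'\,d\Gamma_{jk}-\sum_l\cB^{I_l}_\delta\big(\phi\pi_j(t_l),\phi'\pi_k(t_l)\big)\right|\le C\left(h+\frac{\delta^{1/4}}h\right).
$$
We first send $\delta\to0$, using \eqref{avg} and the bounds of step 2. We then send $h\to0$. At each time $t\in I_l$, replacing $\pi(t_l)$ by $\pi(t)$ changes the time integrand of $\cB_0^{I_l}$ by at most
$$
C\|\pi_j(t_l)-\pi_j(t)\|_1+C\|\pi_k(t_l)-\pi_k(t)\|_1,
$$
and this tends to $0$ uniformly in $t$. We now let $T,\phi,\phi'$ range over countable dense families. It follows that, almost surely, $\Gamma_{jk}$ is the image of
\be\label{GammaLimit}
a_{jk}(v-v')f_j(t,x,v)f_k(t,x,v')\,dtdxdvdv'
\ee
under the map $(t,x,v,v')\mapsto(t,(x-tv,v),(x-tv',v'))$. As $\sum_{j,k}\Gamma_{jk}$ is finite, $Q^\pm_m(f)$ is integrable.

4. {\it The equation.} For $\phi\in C_c(\Z)$, the particle system satisfies the exact balance law
\begin{align*}
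\int\phi\,d\pi_m^\e(t)&=\frac{1_{\{m=1\}}}\mu\sum_{z\in\omega}\phi(z)+\frac12\sum_{j+k=m}\int_{[0,t]\times\Z^2}\phi\Big(\frac{jz+kz'}m\Big)d\Gamma^\e_{jk}\\
&\qquad-\sum_{k\ge1}\int_{[0,t]\times\Z^2}\phi(z)\,d\Gamma^\e_{mk}.
\end{align*}
By Corollary \ref{Counts} $(ii)$, the terms with $k>L$ in the last sum have expected total at most $CL^{-1/d}+o(1)$. In the finitely many remaining terms, Corollary \ref{Counts} $(iv)$ lets us cut off the speeds at level $r$, at an expected cost of at most $C_L/r$. On the support of $\Gamma^\e_{jk}$, the two centers are at a bounded distance at the time of the merger. Thus the truncated integrands may be taken to have compact support.

We send $\e\to0$, then $r\to\infty$, and then $L\to\infty$. The balance law follows for $\pi$ and $\Gamma$, almost surely for each $t$ and $\phi$. By continuity, it holds almost surely for all $t$ and $\phi$. In view of \eqref{GammaLimit}, this is \eqref{mild}.
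\end{proof}

\subsection{Uniqueness and convergence}

\begin{proof}[Proof of Theorem \ref{convThm}]
1. {\it A pointwise bound.} Suppose $f_0\le\alpha e^{-\beta|v|^2-\beta'|x|^2}$ with $\beta'\ge0$. By \eqref{data}, this always holds with $\beta'=0$. Put
$$
\Theta(t)=\int_0^t(\beta+\beta's^2)^{-(d+1)/2}ds.
$$
Choose $C_d$ so that $\int a_{jk}(w)e^{-b|w|^2/2}dw\le C_d(j+k)b^{-(d+1)/2}$ for all $j,k$ and $b>0$. Let $c_1=1$ and $c_m=\sum_{j+k=m}c_jc_k$. These are the Catalan numbers, so $c_m\le4^{m-1}$. We claim that every weak solution satisfies
\be\label{pointwise}
f_m(t,x+tv,v)\le\alpha c_m\big(C_d\alpha\Theta(t)\big)^{m-1}e^{-m(\beta|v|^2+\beta'|x|^2)}.
\ee
For $m=1$, this follows from \eqref{mild} on dropping the loss term. For $m=j+k$, observe that
$$
j\Big|v+\frac kmw\Big|^2+k\Big|v-\frac jmw\Big|^2=m|v|^2+\frac{jk}m|w|^2,\qquad\frac{jk}m\ge\frac12.
$$
The same identity holds with $x$ and $-tw$ in place of $v$ and $w$. By induction,
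$$
Q_m^+(f)(t,x+tv,v)\le\frac m2\,\alpha^2c_mC_d\big(C_d\alpha\Theta(t)\big)^{m-2}\Theta'(t)\,e^{-m(\beta|v|^2+\beta'|x|^2)}.
$$
Integrating in time gives \eqref{pointwise}, since $m\le2(m-1)$.

Every weak solution is therefore regular on $[0,T]$ when $4C_d\alpha\Theta(T)<1$. Weak solutions exist by Theorem \ref{mainThm}, and $\Theta$ is bounded if $\beta'>0$. This proves $(ii)$.

2. {\it Uniqueness.} Write $y=(m,v)$, and let $y\oplus y'$ be the mass and velocity resulting from a merger. Integration in $y$ includes summation in $m$. The weight $\psi$ is the sum of $m^{(d-1)/d}$ and $|mv|\,m^{-1/d}$. Consequently, $\psi_K=\psi1_{\{m\le K\}}$ and the collision rate $a(y,y')=a_{mm'}(v-v')$ satisfy
\be\label{subadd}
\psi_K(y\oplus y')\le\psi_K(y)+\psi_K(y'),\qquad a(y,y')\le C\psi(y)\psi(y').
\ee
Let $f$ be regular on $[0,T]$ and let $\tilde f$ be any weak solution. Put $u=\tilde f-f$, $b=\min(f,\tilde f)$ and $\chi=\psi_K\operatorname{sgn}u$. By \eqref{mild}, $u$ is absolutely continuous along almost every line. Hence
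$$
\frac d{dt}\iint\psi_K|u|\,dydx=\frac12\iiint a\,\big[\chi(y\oplus y')-\chi(y)-\chi(y')\big]\,(\tilde f\otimes\tilde f-f\otimes f)\,dydy'dx.
$$
Each term involves a factor of mass at most $K$, so it converges absolutely by \eqref{energy} and \eqref{pointwise}. Now
$$
\tilde f\otimes\tilde f-f\otimes f=u_+\otimes u_+-u_-\otimes u_-+u\otimes b+b\otimes u.
$$
By \eqref{subadd}, the first two terms make nonpositive contributions. For the other two, we use
$$
u(y)\big[\chi(y\oplus y')-\chi(y)-\chi(y')\big]\le|u(y)|\big[\psi_K(y\oplus y')-\psi_K(y)+\psi_K(y')\big]\le2|u(y)|\psi(y')
$$
and $b\le f$. We integrate in time and send $K\to\infty$ to find
\be\label{gronwall}
\iint\psi|u(t)|\,dydx\le C\int_0^t\Big\|\int\psi^2f(s)\,dy\Big\|_{L^\infty}\iint\psi|u(s)|\,dydx\,ds.
\ee
The left side is bounded in $t$ by \eqref{energy}. Gronwall's inequality and \eqref{regular} give $u=0$ on $[0,T]$.

Every limit in Theorem \ref{mainThm} thus equals $f$ on $[0,T]$. Skorokhod convergence to a continuous path is locally uniform, so $(i)$ follows.

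3. {\it Homogeneous data.} Under the assumptions of $(iii)$, induction on $m$ shows that every weak solution vanishes for $|v|>V_0$. For such velocities, $a_{jk}\le C(j+k)$ and $\psi\le Cm$.

We first construct the homogeneous solution. With $a_{jk}$ replaced by $a_{jk}1_{\{j+k\le n\}}$, the homogeneous equation is a quadratic ODE in $L^1(\{|v|\le V_0\})^n$. It preserves positivity and mass, so it has a global solution $f^n$ with datum $G$. The moments $S_p=\int m^pf^n\,dy$ satisfy
$$
\dot S_2\le CS_1S_2,\qquad\dot S_3\le C(S_1S_3+S_2^2).
$$
They are thus locally bounded in time, uniformly in $n$. Moreover, $f^n$ solves the untruncated equation up to an error whose norm in $L^1(\psi\,dy)$ is at most $CS_1S_3/n$. The argument of step 2, without the variable $x$, shows that $f^n$ is a Cauchy sequence in this norm, locally uniformly in time. Its limit $f$ is a homogeneous solution with $\int\psi^2f\,dy$ locally bounded, and it satisfies \eqref{pointwise} with $\beta'=0$.

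Now let $\tilde f$ be any weak solution with datum $f_0$. The indicator function of the cone $|x|+V_0t<R_0$ is nonincreasing along every line of speed at most $V_0$. We may therefore insert it in step 2 and obtain \eqref{gronwall} with the integrals restricted to the cone. It follows that $\tilde f=f$ there, and $(iii)$ is a consequence of Theorem \ref{mainThm}.
\end{proof}

\appendix

\section{Velocity averaging}

Here we verify \eqref{avg}, using the Fourier argument of \cite{GLPS}.

\begin{prop}\label{Averaging}
Suppose $u,u'\in L^2(\Z)$ are real valued and vanish for $|v|>r$, and $I\subset[0,T]$ is an interval. Then \eqref{avg} holds with a constant depending only on $d,j,k,r$ and $T$.
\end{prop}
\begin{proof}
Put $w=v-v'$ and $\ell=j^{1/d}+k^{1/d}$. For $w\ne0$, we have $\tau(z,z')=t$ exactly when
$$
x'-x=tw+\e\ell e
$$
for a unit vector $e$ with $e\cdot w\ge0$. In the coordinates $(t,e)$, Lebesgue measure in $x'$ equals $(\e\ell)^{d-1}(e\cdot w)_+\,de\,dt$. By \eqref{BG} and Plancherel's theorem in $x$, each of the forms $\cA^I_\e$, $\cB^I_\delta$ and $\cB^I_0$ can be written as
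$$
(2\pi)^{-d}\iiint p(\xi,w)\,q(\xi,w)\,\overline{\hat u(\xi,v)}\,\hat u'(\xi,v')\,dvdv'd\xi,\qquad p(\xi,w)=\int_Ie^{it\xi\cdot w}dt.
$$
The factor $q$ is, respectively,
$$
\ell^{d-1}\int_{S^{d-1}}(e\cdot w)_+\exp(i\e\ell\,\xi\cdot e)\,de,\qquad a_{jk}(w)e^{-\delta|\xi|^2},\qquad a_{jk}(w).
$$
Note that $\int_{S^{d-1}}(e\cdot w)_+de=\kappa|w|$. For $|w|\le2r$, the first two factors thus differ from the third by at most $C\min\{1,\eta|\xi|\}$, with $\eta=\e$ and $\eta=\sqrt\delta$, respectively.

Since $|p|\le\min\{T,2/|\xi\cdot w|\}$,
$$
\iint_{|v|,|v'|\le r}|p(\xi,v-v')|^2\,dvdv'\le\frac C{|\xi|}.
$$
For each $\xi$, the difference of the kernels therefore has Hilbert--Schmidt norm in $(v,v')$ at most
$$
C|\xi|^{-1/2}\min\{1,\eta|\xi|\}\le C\eta^{1/2}.
$$
The Cauchy--Schwarz inequality in $\xi$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BD} S.~Bianchini and S.~Daneri. On the sticky particle solutions to the multi-dimensional pressureless Euler equations. {\em J. Differential Equations}, 368:173--202, 2023.

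\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, and S.~Simonella. Cluster expansion for a dilute hard sphere gas dynamics. {\em J. Math. Phys.}, 63:073301, 2022.

\bibitem{BG} Y.~Brenier and E.~Grenier. Sticky particles and scalar conservation laws. {\em SIAM J. Numer. Anal.}, 35(6):2317--2328, 1998.

\bibitem{BN} A.~Bressan and T.~Nguyen. Non-existence and non-uniqueness for multidimensional sticky particle systems. {\em Kinet. Relat. Models}, 7(2):205--218, 2014.

\bibitem{CPY} G.~F. Carnevale, Y.~Pomeau, and W.~R. Young. Statistics of ballistic agglomeration. {\em Phys. Rev. Lett.}, 64:2913--2916, 1990.

\bibitem{DHM} Y.~Deng, Z.~Hani, and X.~Ma. Long time derivation of the Boltzmann equation from hard sphere dynamics. arXiv:2408.07818, 2024.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions. On the Cauchy problem for Boltzmann equations: global existence and weak stability. {\em Ann. of Math. (2)}, 130:321--366, 1989.

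\bibitem{ERS} W.~E, Y.~Rykov, and Y.~Sinai. Generalized variational principles, global weak solutions and behavior with random initial data for systems of conservation laws arising in adhesion particle dynamics. {\em Comm. Math. Phys.}, 177(2):349--380, 1996.

\bibitem{ELM} M.~Escobedo, P.~Lauren\c{c}ot, and S.~Mischler. On a kinetic equation for coalescing particles. {\em Comm. Math. Phys.}, 246:237--267, 2004.

\bibitem{EK} S.~N. Ethier and T.~G. Kurtz. {\em Markov processes: characterization and convergence}. Wiley, New York, 1986.

\bibitem{GLPS} F.~Golse, P.-L. Lions, B.~Perthame, and R.~Sentis. Regularity of the moments of the solution of a transport equation. {\em J. Funct. Anal.}, 76:110--125, 1988.

\bibitem{HR} A.~Hammond and F.~Rezakhanlou. The kinetic limit of a system of coagulating Brownian particles. {\em Arch. Ration. Mech. Anal.}, 185:1--67, 2007.

\bibitem{Hynd} R.~Hynd. Sticky particles and the pressureless Euler equations in one spatial dimension. arXiv:1804.09340, 2018.

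\bibitem{HK} R.~Hynd and H.~K. Kim. Uniqueness of pressureless flow. arXiv:2610.11927, 2026.

\bibitem{IP} R.~Illner and M.~Pulvirenti. Global validity of the Boltzmann equation for two- and three-dimensional rare gas in vacuum: erratum and improved result. {\em Comm. Math. Phys.}, 121:143--146, 1989.

\bibitem{IS} R.~Illner and M.~Shinbrot. The Boltzmann equation: global existence for a rare gas in an infinite vacuum. {\em Comm. Math. Phys.}, 95:217--226, 1984.

\bibitem{Lanford} O.~E. Lanford. Time evolution of large classical systems. In {\em Dynamical systems, theory and applications}, Lecture Notes in Phys. 38, pages 1--111. Springer, Berlin, 1975.

\bibitem{LN} R.~Lang and X.~X. Nguyen. Smoluchowski's theory of coagulation in colloids holds rigorously in the Boltzmann--Grad limit. {\em Z. Wahrsch. Verw. Gebiete}, 54:227--280, 1980.

\bibitem{LP} G.~Last and M.~Penrose. {\em Lectures on the Poisson process}. Cambridge University Press, Cambridge, 2018.

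\bibitem{MT1} K.~Matthies and F.~Theil. Validity and failure of the Boltzmann approximation of kinetic annihilation. {\em J. Nonlinear Sci.}, 20:1--46, 2010.

\bibitem{MT2} K.~Matthies and F.~Theil. A semigroup approach to the justification of kinetic theory. {\em SIAM J. Math. Anal.}, 44:4345--4379, 2012.

\bibitem{Norris} J.~R. Norris. Cluster coagulation. {\em Comm. Math. Phys.}, 209:407--435, 2000.

\bibitem{NV} A.~Nota and J.~J.~L. Vel\'azquez. On the growth of a particle coalescing in a Poisson distribution of obstacles. {\em Comm. Math. Phys.}, 354:957--1013, 2017.

\bibitem{Rez} F.~Rezakhanlou. Boltzmann--Grad limits for stochastic hard sphere models. {\em Comm. Math. Phys.}, 248:553--637, 2004.

\end{thebibliography}

\end{document}
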